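\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\meas}{\operatorname{meas}}

\begin{document}

\title[Large derivatives and Collet--Eckmann]{Almost every real polynomial\\ with large derivatives is Collet--Eckmann}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider real polynomials of any degree whose critical points are real and simple. Assume that the derivative tends to infinity, at no prescribed rate, along every critical orbit that is not attracted to a sink or to infinity. We prove that the critical values of such a map unfold transversally on all small scales. We deduce that these maps are Collet--Eckmann outside a set of Hausdorff dimension smaller than that of the parameter space. This is one of the two statements into which the ``regular or Collet--Eckmann'' conjecture splits in higher degree. The other one remains open.
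\end{abstract}

\maketitle

\section{Introduction}

This paper extends the measure-theoretic study of the real quadratic family to polynomials with several critical points, under a weak expansion assumption on the critical orbits.

Lyubich \cite{L} proved that almost every real quadratic polynomial is regular or stochastic, and he expected the same in higher degree. This is the one-dimensional case of the program of Palis \cite{P}. For one critical point much more is now known. A typical non-regular quadratic map is Collet--Eckmann \cite{AM}, and the dichotomy holds in non-trivial analytic unimodal families \cite{ALM}; see \cite{ALS} for critical points of higher order. These results compare phase and parameter by means of holomorphic motions in one complex variable, a tool that is lost when there are two critical points. In that case regular maps are dense \cite{KSS} and solenoidal attractors of bounded type are negligible \cite{Sm}, but the conjecture is open. We fall short of proving it; the part that is missing is described below.

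Fix $d\ge2$, and let $E$ be the space of real polynomials of degree at most $d-2$. Let $\PP$ be the set of polynomials $\pm x^d+u$, $u\in E$, with $d-1$ distinct real critical points. It is an open subset of two copies of $\R^{d-1}$. For $f\in\PP$, let $J$ be the set of real points that are attracted neither to an attracting cycle nor to infinity, and let $\CC$ be the set of critical points in $J$. The map is \emph{regular} if $\CC=\emptyset$.

Put $s(x)=\min(1,\dist(x,\operatorname{Crit}f))$. To a critical point $c$ we attach the quantities
\[
x_j=f^{j+1}(c),\quad D_j=Df^j(x_0),\quad s_j=s(x_j),\quad a_j=\frac{|D_j|}{s_j},\quad A_n=\sum_{j<n}a_j,
\]
\[
T_n(u)=u(c)+\sum_{j<n}\frac{u(x_j)}{D_{j+1}} .
\]
The derivative of $x_n$ in a parameter direction $u\in E$ is $D_nT_n(u)$. The number $1/A_n$ is the scale on which $f^n$ has bounded distortion near the critical value. We say that $f$ has \emph{large derivatives} if $|D_n|\to\infty$ for every $c\in\CC$. It is \emph{Collet--Eckmann} if $|D_n|$ grows exponentially for every $c\in\CC$.

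Under the large derivatives condition the series $T_\infty(u)$ need not converge, so transversality has to be formulated scale by scale.

\begin{thm}[Transversality]\label{trans}
Let $f\in\PP$ have large derivatives. For $c\in\CC$, let $n(c,\rho)\le\infty$ be the first $n$ with $\dist(x_n,\CC)\le\rho$. Let $\eps>0$, and let $\rho$ be a sufficiently small power of $1/2$. Then for every $y\in\R^{\CC}$ there is $u\in E$ with $|u|\le\rho^{-\eps}|y|$ such that $T_{n(c,\rho)}(u)=y_c$ for every $c\in\CC$.
\end{thm}

\begin{thm}[Large derivatives imply Collet--Eckmann]\label{main}
The set of $f\in\PP$ that have large derivatives but are not Collet--Eckmann has Hausdorff dimension at most $d-1-\eps_0$, where $\eps_0>0$ is an absolute constant. In particular, it has zero Lebesgue measure.
\end{thm}

The closest earlier results assume the summability condition $\sum|D_n|^{-1}<\infty$. Under that condition Levin \cite{Le} proved transversality (see also \cite{Av}). Gao and Shen \cite{GS}, building on Tsujii's version \cite{T1} of Jakobson's theorem \cite{J}, then proved that almost every summable polynomial without attracting cycles is Collet--Eckmann. The large derivatives condition comes from Bruin, Rivera-Letelier, Shen and van Strien \cite{BRSS}. They showed that, for interval maps with only repelling cycles, it implies the existence of an absolutely continuous invariant probability measure. Theorem \ref{main} removes all growth assumptions from the theorem of Gao and Shen, allows attracting cycles, and bounds the dimension of the exceptional set.

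Write $\PP=\mathcal R\cup\mathcal L\cup\mathcal B$. Here $\mathcal R$ consists of the regular maps and $\mathcal L$ of the non-regular maps with large derivatives. The remainder $\mathcal B$ consists of the maps with $\liminf|D_n|<\infty$ for some $c\in\CC$. By Theorem \ref{main}, \emph{almost every $f\in\PP$ is regular or Collet--Eckmann if and only if $\meas(\mathcal B)=0$.} We do not prove that $\meas(\mathcal B)=0$. Since $\mathcal B$ contains the infinitely renormalizable maps, this would include the counterpart of the main step of \cite{L}.

A close return of the critical orbit shows up as a jump of the sequence $A_n$. Call $c$ \emph{$\eta$-shallow} if there is $M>1$ such that, for all large $n$,
\begin{equation}\label{shallow}
\prod_{1\le j<n,\ A_{j+1}>MA_j}\frac{A_{j+1}}{A_j}\le A_n^{\eta}.
\end{equation}
Theorem \ref{main} is the combination of the next two statements.

\begin{thm}\label{param}
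Let $0<\eta<1$. The set of $f\in\PP$ with large derivatives for which some $c\in\CC$ is not $\eta$-shallow has Hausdorff dimension at most $d-1-\eta/12$.
\end{thm}

\begin{thm}\label{determ}
If $f\in\PP$ has large derivatives and every $c\in\CC$ is $10^{-3}$-shallow, then $f$ is Collet--Eckmann.
\end{thm}

The proofs have three ingredients. The first replaces the limit $T_\infty$ by a cocycle over scales. We record the velocities of the critical values relative to the dynamics outside a $\rho$-neighborhood of $\CC$. The passage from $\rho$ to $\rho/2$ is a small perturbation of the restriction operator on H\"older functions, so it preserves a cone. The Thurston contraction for quadratic differentials, used as in \cite{T2,Av,Le}, shows that polynomial perturbations reach this cone with full rank.

The second ingredient takes the place of the parapuzzle. Since the velocities do not converge, round balls in $\PP$ are not adapted to the critical orbits. We use instead the ellipsoids of an explicit quadratic form attached to a piece of one critical orbit. This form is slowly varying in the sense of H\"ormander \cite[\S18.4]{H}, and that suffices for a Vitali covering argument.

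The third is a monotone quantity that converts \eqref{shallow} into growth of the derivative. The binding argument of Benedicks and Carleson \cite{BC} then shows that the growth is exponential in time.

\smallskip\noindent{\bf Notations.}
$B(c,r)=(c-r,c+r)$, and $U(\rho)$ is the closed $\rho$-neighborhood of $\CC$ in $\R$. We fix a norm $|u|$ on $E$. We write $\alpha\lesssim\beta$ for $\alpha\le C\beta$, and $\alpha\asymp\beta$ for $\alpha\lesssim\beta\lesssim\alpha$. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\rho$, uniformly in the points, times and perturbations involved. Finally, $S_n=\sum_{j<n}|D_{j+1}|^{-1}$.

\section{Distortion, first returns and sums along orbits}\label{phase}

In \S\S\ref{phase} and \ref{transsec} we fix a non-regular $f\in\PP$ with large derivatives. Constants may depend on $f$.

\subsection{Standard tools}
On bounded sets, $|f'|\asymp s$. The set $J$ is compact and forward invariant, and $J\cap U(\rho)=\{x\in J: s(x)\le\rho\}$ for small $\rho$. For $x\in J$ put
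\[
A(x,n)=\sum_{j<n}\frac{|Df^j(x)|}{s(f^jx)} .
\]
We use three classical facts; see \cite{MvS}.

\smallskip\noindent(D) \emph{Distortion.} There is $c_0>0$ such that, if $x\in J$ and $|x-y|A(x,n)\le c_0$, then for $j\le n$,
\[
|f^jx-f^jy|\le2|x-y||Df^j(x)|,\qquad
\Bigl|\log\frac{Df^j(y)}{Df^j(x)}\Bigr|\lesssim|x-y|A(x,n),
\]
and $s(f^jy)\asymp s(f^jx)$ for $j<n$. This follows by induction on $j$ from $|f''/f'|\lesssim1/s$.

\smallskip\noindent(K) \emph{Koebe.} Let $\psi$ be a real inverse branch of an iterate of $f$, defined on an interval $G$. Since $f$ has negative Schwarzian derivative, $|\psi'|^{-1/2}$ is concave. Since all critical points are real, $\psi$ extends univalently to the disk with diameter $G$.

\smallskip\noindent(M) \emph{Ma\~n\'e.} For every $\rho>0$ there is $C_\rho$ such that, if $x\in J$ and $f^jx\notin U(\rho)$ for $j<n$, then $|Df^n(x)|\ge C_\rho^{-1}e^{n/C_\rho}$. The theorem applies because all cycles in $J$ are repelling: a parabolic cycle would attract a point of $\CC$, and for that point $D_n\to0$.

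\subsection{First returns}
The first half of the next proof establishes the backward contraction property of Rivera-Letelier \cite{RL}. The argument is that of \cite{BRSS}.

\begin{lem}\label{return}
There is a function $\Lambda(\rho)$, tending to infinity as $\rho\to0$, such that if $y\in J\cap U(\rho)$ first returns to $U(\rho)$ at time $n\ge1$, then
\[
|Df^{n-1}(fy)|\ge\Lambda(\rho)/\rho .
\]
\end{lem}

\begin{proof}
Fix $R>2$. We claim that the following holds for small $r$: if $c'\in\CC$, $n\ge1$, and a component $H_0$ of $f^{-n}B(c',r)$ contains a critical point $c$, then $c\in\CC$ and $H_0\subset B(c,r/R)$.

Let $H_j\subset G_j$ be the components containing $f^jH_0$ of the preimages of $B(c',r)$ and $B(c',2r)$ under $f^{n-j}$. Let $j<n$ be maximal such that $G_j$ contains a critical point. Let $c_1\in G_j$ be a critical point nearest to $H_j$, with $c_1=c$ if $j=0$. The orbits of the critical points outside $\CC$ stay away from $\CC$, so $c_1\in\CC$. No point of $\CC$ is mapped into $\CC$, so $n-j$ is large when $r$ is small. As $|f'|\lesssim r$ on $G_n$, we get
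\[
|Df^{n-j-1}(fc_1)|\ge L/r,\qquad\text{where } L\to\infty\text{ as } r\to0 .
\]
Let $\psi:G_n\to G_{j+1}$ be the inverse branch. By the concavity in (K), $|\psi'|\le16r/L$ on the convex hull of $H_n$ and $f^{n-j}(c_1)$. So $f$ maps the convex hull of $H_j$ and $c_1$ into an interval of length at most $64r^2/L$. Hence $H_j\subset B(c_1,r/R)$. If $j>0$, the claim follows by induction on $n$, applied to the pullback of $B(c_1,r)$ by $f^j$.

Now let $y$ be near $c\in\CC$ and $f^ny$ near $c'\in\CC$. Pull $G_n=B(c',R\rho)$ back along the orbit of $y$. If some $G_j$ with $0<j<n$ contained a critical point, it would lie in $U(\rho)$ by the claim, which is impossible. So $f^{n-1}:G_1\to G_n$ is a diffeomorphism. The claim also shows that $G_0$ does not contain $B(c,2\rho)$, and so $\dist(fy,\partial G_1)\lesssim\rho^2$. The Koebe one-quarter theorem gives $|Df^{n-1}(fy)|\gtrsim R/\rho$, with a constant independent of $R$.
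\end{proof}

\subsection{Sums along orbits}
The bound on $A(x,n)$ in part (a) below is of the type proved by Shen \cite{Sh} for summable maps.

\begin{lem}\label{sums}
Let $x\in J$, and let $f^jx\notin U(\rho)$ for $0\le j<n$.

{\rm(a)} Fix $K\ge1$. If $f^nx\in U(K\rho)$, then
\[
\sum_{j<n}\frac{|Df^j(x)|}{\sqrt{s(f^jx)}}\le o(1)\frac{|Df^n(x)|}{\sqrt\rho},
\qquad\text{and hence}\qquad A(x,n)\le o(1)\frac{|Df^n(x)|}{\rho}.
\]

{\rm(b)} Wherever $f^nx$ lies, $A(x,n)\lesssim\rho^{-2}|Df^n(x)|$.
\end{lem}

\begin{proof}
(a) Let $\kappa_K(\rho)$ be the best constant in the first inequality. By (M) it is bounded when $\rho$ stays away from $0$. Cut the orbit at its visits to $U(K\rho)$. By Lemma \ref{return}, the derivative grows by a factor $\gtrsim\Lambda(K\rho)/K$ from each visit to the next. Summing the resulting geometric series over the visits, and over the stretches that precede them, we obtain
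\[
\kappa_K(\rho)\le(1+o(1))K^{-1/2}\kappa_1(K\rho)+o(1).
\]
Since $\kappa_1\le\kappa_2$, the case $K=2$ gives $\kappa_1(\rho)\to0$. Then $\kappa_K(\rho)\to0$ for every $K$.

(b) Let $e(\rho)$ be the infimum of $|Df^m(fy)|$ over $y\in J\cap U(\rho)$ and $m\ge0$ such that $f^jy\notin U(\rho)$ for $1\le j\le m$. Cut such an orbit just after each visit to $U(2\rho)$. For small $\rho$, every piece but the last has derivative $\gtrsim\Lambda(2\rho)$, so $e(\rho)\ge e(2\rho)$. With (M), this bounds $e(\rho)$ from below.

Let $b(\rho)$ be the best constant in $A(x,n)\le b(\rho)|Df^n(x)|$. Let $\tau<n$ be the last visit to $U(2\rho)$, if there is one. Then $|Df^n(x)|\gtrsim\rho|Df^\tau(x)|$, and by (a) the terms with $j\le\tau$ add up to $O(|Df^\tau(x)|/\rho)$. Therefore $b(\rho)\le C\rho^{-2}+b(2\rho)$, and (b) follows.
\end{proof}

\begin{lem}\label{abs}
Let $\rho\le r$ be small powers of $1/2$. Let $c\in\CC$, and suppose that $x_j\notin U(\rho)$ for $j<n$. Then
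\[
\sum_{j<n,\ x_j\in U(r)}|D_{j+1}|^{-1}\lesssim(r/\rho)^{1/10},\qquad S_n\lesssim\rho^{-1/10}.
\]
\end{lem}

\begin{proof}
Let $\sigma(\rho)$ be the supremum over $y\in J\cap U(\rho)$ of $1+\sum|Df^j(fy)|^{-1}$. Here $j\ge1$ runs over the times before the first return to $U(\rho)$ at which $f^jy\in U(r)$. Then $\sigma(r)=1$. Cut an orbit at those returns to $U(\rho)$ that precede its first return to $U(\rho/2)$. By Lemma \ref{return}, the derivative just after the $m$-th of them is at least $(\Lambda(\rho)/C)^m$. So $\sigma(\rho/2)\le(1+o(1))\sigma(\rho)$, which gives the first bound. Without the restriction to $U(r)$ the same recursion holds, and its initial value is finite by (M).
\end{proof}

\section{Transversality}\label{transsec}

In this section $\rho$ and $r$ are small powers of $1/2$.

\subsection{Cut-off velocities}
Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $\chi_\rho(x)=\chi(\dist(x,\CC)/\rho)$. For a $C^1$ function $u$ and $x\in J$, define
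\[
V_\rho(x)=\sum_{j\ge0}\frac{u(f^jx)}{Df^{j+1}(x)}\prod_{i\le j}\bigl(1-\chi_\rho(f^ix)\bigr),
\qquad W_\rho=u+V_\rho\circ f .
\]
Terms with a vanishing product are omitted. By (M) the series converges, and $|V_\rho|\le C(\rho)\sup_J|u|$. Both functions are linear in $u$, and
\begin{equation}\label{coh}
f'\,V_\rho=(1-\chi_\rho)W_\rho .
\end{equation}
Thus $W_\rho(c)$ is the velocity of the critical value relative to the orbits that avoid $U(\rho)$. More precisely, if $x_i\notin U(\rho)$ for $i<j$, then
\begin{equation}\label{TW}
W_\rho(c)=T_j(u)+V_\rho(x_j)/D_j .
\end{equation}

Put $Z_\rho=V_{\rho/2}-V_\rho$ and $\psi_\rho=\chi_\rho-\chi_{\rho/2}$. Then $W_{\rho/2}-W_\rho=Z_\rho\circ f$. By \eqref{coh}, $f'Z_\rho=(1-\chi_{\rho/2})Z_\rho\circ f+\psi_\rho W_\rho$. Iterating this and using (M), we get
\begin{equation}\label{Z}
Z_\rho(x)=\sum_{j\ge0}\frac{(\psi_\rho W_\rho)(f^jx)}{Df^{j+1}(x)}\prod_{i<j}\bigl(1-\chi_{\rho/2}(f^ix)\bigr).
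\end{equation}
The $j$-th term can be non-zero only if $f^jx\in U(\rho)$ and the orbit avoids $U(\rho/4)$ up to time $j$ inclusive.

\subsection{Change of scale}
For a function $W$ on $J\cap U(\rho)$, let
\[
|W|_\CC=\max_{c\in\CC}|W(c)|,\qquad
[W]_\rho=\sup\frac{|W(y)-W(y')|}{(|y-y'|/\rho)^{1/2}},\qquad
\|W\|_\rho=|W|_\CC+[W]_\rho ,
\]
where $y,y'\in J$ lie in the same component of $U(\rho)$. Note that $\sup|W|\le\|W\|_\rho$.

\begin{lem}\label{step}
We have $\|W_{\rho/2}-W_\rho\|_\rho\le o(1)\|W_\rho\|_\rho$. For each fixed $\rho$, $\|W_\rho\|_\rho\le C(\rho)\|u\|_{C^1}$, with the norm taken on a compact interval containing a neighborhood of $J$.
\end{lem}

\begin{proof}
We begin with the first statement. Normalize $\|W_\rho\|_\rho=1$, and write $y_i=f^iy$ for $y\in J\cap U(\rho)$. By \eqref{Z}, $W_{\rho/2}-W_\rho=\sum_{n\ge1}\phi_n$, where
\[
\phi_n(y)=\frac{(\psi_\rho W_\rho)(y_n)}{Df^n(fy)}\prod_{0<i<n}\bigl(1-\chi_{\rho/2}(y_i)\bigr).
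\]
Call $n$ \emph{active} for $y$ if $y_n\in U(\rho)$ and $y_i\notin U(\rho/4)$ for $0<i\le n$. Put $L_n(y)=|Df^n(fy)|$. By Lemma \ref{return}, $L_n(y)\ge(\Lambda(\rho)/C)^m$ at the $m$-th active time. Hence
\begin{equation}\label{geom}
\sum_{n\text{ active for }y}L_n(y)^{-1/2}=o(1).
\end{equation}
In particular $\sum|\phi_n|=o(1)$.

Let $y'$ be a second point in the same component, and put $h=|y-y'|/\rho$. Then $|fy-fy'|\lesssim h\rho^2$. If $n$ is active for $y$, Lemma \ref{sums}(a) gives $A(fy,n)\lesssim L_n(y)/\rho^2$.

Suppose that $n$ is active for $y$ and $hL_n(y)\le c_1$, where $c_1$ is a small constant. Then (D) applies. It shows that $|y_n-y_n'|\lesssim hL_n(y)\rho$, and that the two derivatives agree up to a relative error $O(hL_n(y))$. The two products differ by at most
\[
C\sum_{0<i<n,\ s(y_i)\lesssim\rho}\frac{|y_i-y_i'|}{\rho}\lesssim|fy-fy'|\,A(fy,n)\lesssim hL_n(y).
\]
The function $\psi_\rho W_\rho$, extended by zero, has bounded H\"older norm on the scale $\rho$. So
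\[
|\phi_n(y)-\phi_n(y')|\lesssim h^{1/2}L_n(y)^{-1/2}.
\]
The same holds with $y$ and $y'$ interchanged.

In the remaining case, $hL_n>c_1$ at each of the two points for which $n$ is active. At such a point $|\phi_n|\lesssim1/L_n\lesssim h^{1/2}L_n^{-1/2}$. Summing over $n$ with \eqref{geom} proves the first statement.

For the second, apply the same alternative to the series defining $V_\rho\circ f$. Here $\rho$ is fixed. By (M), along an orbit that avoids $U(\rho/2)$ the number $L_n$ grows exponentially and $A(fy,n)\le C(\rho)L_n$.
\end{proof}

\subsection{The invariant cone}
Restriction from $U(\rho)$ to $U(\rho/2)$ contracts the H\"older seminorm, so Lemma \ref{step} gives
\[
|W_{\rho/2}-W_\rho|_\CC\le o(1)\|W_\rho\|_\rho,\qquad
[W_{\rho/2}]_{\rho/2}\le2^{-1/2}[W_\rho]_\rho+o(1)\|W_\rho\|_\rho .
\]
Say that $u$ is \emph{vertical at scale $\rho$} if $[W_\rho]_\rho<|W_\rho|_\CC$. This is a $C^1$-open condition. By the two inequalities, there is $\rho_*$ with the following properties.

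\smallskip\noindent(V) If $u$ is vertical at a scale $\rho\le\rho_*$, then it is vertical at scale $\rho/2$, and $|W_{\rho/2}|_\CC=(1+o(1))|W_\rho|_\CC$.

\smallskip\noindent(H) If $u$ is vertical at no scale $\rho\le\rho_*$, then $\|W_\rho\|_\rho=O(\rho^{2/5})$.

\begin{prop}\label{rank}
Let $k=|\CC|$. There are a scale $\rho_1\le\rho_*$ and a $k$-dimensional subspace $E'\subset E$ all of whose non-zero vectors are vertical at scale $\rho_1$.
\end{prop}

\begin{proof}
\emph{Step 1: polynomials of high degree.} Take $\rho$ small. For $c\in\CC$, let $u_c$ be a smooth function supported in $B(c,\rho/2)$ and equal to $1$ on $B(c,\rho/4)$, with $\|u_c\|_\rho\lesssim1$. For this perturbation $V_\rho=0$ and $W_\rho=u_c$. Two applications of Lemma \ref{step} show that, in the norm $\|\cdot\|_{\rho/4}$, the function $W_{\rho/4}$ is $o(1)$-close to the indicator of the component of $U(\rho/4)$ containing $c$. So all non-zero linear combinations of the $u_c$ are vertical at scale $\rho/4$. This remains true for the span $F$ of sufficiently good $C^1$-approximations of the $u_c$ by polynomials.

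We now fix $F$ and let $\rho\to0$. By (V), the map $u\mapsto W_\rho|_\CC$ is an isomorphism $F\to\R^\CC$, and its inverse has norm $O(\rho^{-1/10})$.

\emph{Step 2: a functional that is small on $E$.} Let $E^h$ be the subspace of those $u\in E$ for which $\|W_\rho\|_\rho=O(\rho^{2/5})$, and let $E'$ be a complement. By (H), every non-zero $u\in E'$ is vertical at some scale. By (V) and compactness of the unit sphere, one scale $\rho_1$ serves for all of them. In particular $\dim E'\le k$.

Suppose that $\dim E'<k$. For each $\rho$, choose a unit vector $(\alpha_c)\in\R^\CC$ such that the functional
\[
\mu(u)=\sum_c\alpha_cW_\rho(c)
\]
vanishes on $E'$. Then $\mu=O(\rho^{2/5})$ on $E$. We will show that $\mu(u)=O(\rho^{2/5})$ for every fixed polynomial $u$. This contradicts Step 1.

\emph{Step 3: contraction.} The functional $\mu$ is a finite measure on $J$. The orbit of $c$ contributes the mass $\alpha_c\pi_j/D_j$ at $f^j(c)$, where $\pi_j=\prod_{i<j}(1-\chi_\rho(x_i))$. For a bounded function $\beta$ on $J$, telescoping and $f'(c)=0$ give
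\[
\mu(\beta\circ f-f'\beta)=\sum_c\alpha_c\sum_{j\ge0}(\pi_j-\pi_{j+1})\frac{\beta(x_j)}{D_j}=:\int\beta\,d\nu .
\]
If $\pi_j\ne\pi_{j+1}$ then $x_j\in U(\rho)$, so $|D_j|\gtrsim|D_{j+1}|/\rho\gtrsim1/\rho$. Hence $\nu$ has total variation $O(\rho)$. Put
\[
p(z)=\int\frac{d\mu(x)}{z-x},\qquad q(z)=\int\frac{f'(x)\,d\mu(x)}{z-x}.
\]
Then $\omega=f'p-q$ is a polynomial whose coefficients are values of $\mu$ on fixed elements of $E$. So these coefficients are $O(\rho^{2/5})$. For non-real $w$, take $\beta(x)=1/(w-x)$ and use the identity
\[
\frac1{w-f(x)}=\sum_{f(z)=w}\frac1{f'(z)(z-x)} .
\]
We obtain
\[
\sum_{f(z)=w}\frac{q(z)+\omega(z)}{f'(z)^2}-q(w)=\int\frac{d\nu(x)}{w-x}.
\]
Let $\Delta$ be a large round disk, so that $f^{-1}\Delta\Subset\Delta$. The function $q$ is integrable on $\Delta$. Integrating absolute values with respect to area and changing variables, we get
\[
\int_\Delta|q|\le\int_{f^{-1}\Delta}|q|+O(\rho^{2/5}).
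\]
Thus the integral of $|q|$ over $\Delta\smallsetminus f^{-1}\Delta$ is $O(\rho^{2/5})$. Since $q$ is holomorphic there, both $q$ and $p=(q+\omega)/f'$ are $O(\rho^{2/5})$ on a fixed large circle. Integrating over this circle,
\[
\mu(u)=\frac1{2\pi i}\oint u(z)p(z)\,dz=O(\rho^{2/5})
\]
for every polynomial $u$.
\end{proof}

By (V), for $\rho\le\rho_1$ the map $u\mapsto W_\rho|_\CC$ is an isomorphism $E'\to\R^\CC$. Moreover, for every $\eps>0$ there is $C_\eps$ such that, for $u\in E'$ and $\rho\le r\le\rho_1$,
\begin{equation}\label{slow}
\|W_r\|_r\le C_\eps(r/\rho)^\eps|W_\rho|_\CC,\qquad |u|\le C_\eps\rho^{-\eps}|W_\rho|_\CC .
\end{equation}

\subsection{A good parameter direction}
Given a critical point $c$, a time $n$ and a number $t\ge1$, define a Euclidean norm on $E$ by
\begin{equation}\label{norm}
\|u\|^2=t\sum_{j<n}a_jT_j(u)^2+t^2T_n(u)^2+t^{3/2}|u|^2 .
\end{equation}
We will see in \S\ref{parsec} that the critical orbit is under control up to time $n$ in a ball of definite radius for this norm. The next lemma says that, in some direction, the middle term is comparable to the whole sum.

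\begin{lem}\label{good}
Let $c\in\CC$. If $t$ is large enough and $A_n\le t\le a_n$, then $S_n\le t^{1/2}$, and there is $u\in E$ with $T_n(u)\ge1/2$ and $\|u\|\lesssim t$.
\end{lem}

\begin{proof}
Let $K$ be a large constant, and choose $\rho$ with $K\le\rho\sqrt t<2K$. For $j<n$ we have $|D_{j+1}|/s_j^2\asymp a_j\le t$. Since $|D_j|\to\infty$ and all $s_j$ are positive, it follows for large $t$ that $x_j\notin U(\rho)$ for $j<n$. Lemma \ref{abs} then gives $S_n\lesssim\rho^{-1/10}$, which proves the first claim.

Take $u\in E'$ with $W_\rho(c)=1$ and $W_\rho=0$ at the other points of $\CC$. We use \eqref{slow} with $\eps=1/10$. By \eqref{TW}, $T_j(u)=1-V_\rho(x_j)/D_j$ for $j\le n$. For a function $V$ on $J$ write
\[
Q(V)^2=\sum_{j\le n}a_j\bigl(V(x_j)/D_j\bigr)^2 .
\]
We claim that $Q(V_\rho)\lesssim1/\rho$, with a constant independent of $K$. To see this, write $V_\rho=V_{\rho_1}+\sum_{2\rho\le r\le\rho_1}Z_r$. Since $|V_{\rho_1}|\lesssim|u|$ and $a_j/D_j^2\asymp1/|D_{j+1}|$,
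\[
Q(V_{\rho_1})\lesssim|u|(1+S_n)^{1/2}\lesssim\rho^{-3/20}.
\]

Now fix $r$. For $j\le n$, let $\tau=\tau(j)\ge j$ be the next visit to $U(r)$. By \eqref{Z}, $Z_r(x_j)=0$ unless $\tau$ is finite and $s_\tau>r/4$. In that case Lemma \ref{return} shows that the series \eqref{Z} is dominated by a geometric one, and
\[
|Z_r(x_j)/D_j|\lesssim\|W_r\|_r/|D_{\tau+1}| .
\]
By Lemma \ref{sums}(a), the sum of the $a_j$ over all $j$ with this value of $\tau$ is $\lesssim|D_\tau|/r\asymp|D_{\tau+1}|/r^2$. At most one value of $\tau$ is $\ge n$. So by Lemma \ref{abs} and \eqref{slow},
\[
Q(Z_r)^2\lesssim\frac{\|W_r\|_r^2}{r^2}\sum_\tau\frac1{|D_{\tau+1}|}\lesssim\frac{(r/\rho)^{3/10}}{r^2}.
\]
Summing $Q(Z_r)$ over $r$ proves the claim.

Since $a_n\ge t$, the claim gives $t(1-T_n(u))^2\lesssim t/K^2$. So $|T_n(u)-1|\le1/2$ when $K$ is large. It also gives $\sum_{j<n}a_jT_j(u)^2\le2A_n+2Q(V_\rho)^2\lesssim t$. Finally, $|u|\lesssim t^{1/20}$. Hence $\|u\|\lesssim t$.
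\end{proof}

\section{Parameter geometry}\label{parsec}

This section makes no use of the large derivatives condition. Fix a closed ball $\NN\subset\PP$, and a critical point $c$ depending continuously on the map. Constants may depend on $\NN$.

\subsection{Slowly varying norms}
Given $n$ and $t$, write $\|\cdot\|_g$ for the norm \eqref{norm} computed for the map $g$.

\begin{lem}\label{vary}
There is $\gamma_0>0$ with the following property. Let $f\in\NN$ be such that the orbit of $c$ is bounded. Let $t$ be large, $A_n\le t$ and $S_n\le t^{1/2}$. If $g=f+w$ and $\|w\|_f\le\gamma_0$, then the ratios
\[
\frac{D_n(g)}{D_n(f)},\qquad\frac{a_j(g)}{a_j(f)}\ \ (j<n),\qquad\frac{\|u\|_g}{\|u\|_f}\ \ (u\ne0)
\]
lie in $[1/2,2]$, and $|T_n^g(u)-T_n^f(u)|\lesssim\|w\|_f\|u\|_f/t$.
\end{lem}

\begin{proof}
We estimate derivatives in the direction $w$ at any map near $\NN$ for which $A_n\le2t$, $S_n\le2t^{1/2}$, and the points $x_j$, $j<n$, lie in a fixed compact set. All sums run over indices less than $n$. We have $|u|\le t^{-3/4}\|u\|$ and $\sum1/(a_js_j^2)\asymp S_n$. So the Cauchy--Schwarz inequality gives
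\begin{equation}\label{CS}
\begin{gathered}
\sum a_j|T_j(u)|\lesssim\|u\|,\qquad \sum a_j|T_j(u)T_j(w)|\le\frac{\|u\|\|w\|}t,\\
|w|\sum\frac1{s_j}\lesssim\|w\|,\qquad |w|\sum\frac{|T_j(u)|}{s_j}\lesssim\frac{\|u\|\|w\|}t .
\end{gathered}
\end{equation}
Since $\partial_wx_i=D_iT_i(w)$, the quantity $\xi_i=\partial_w\log|f'(x_i)|$ satisfies
\[
|\xi_i|\lesssim a_i|T_i(w)|+|w|/s_i .
\]
The same bound holds for the Lipschitz rate of change of $\log s_i$, and for $|\partial_wx_i|$. By \eqref{CS}, the quantities $\log|D_j|$ for $j\le n$, and $\log a_j$ and $x_j$ for $j<n$, all change at a rate $O(\|w\|)$.

Differentiating $T_j(u)$ and exchanging the order of summation, we find
\[
\partial_wT_j(u)=u'(c)\,\partial_wc+\sum_{i<j}\frac{u'(x_i)T_i(w)}{f'(x_i)}-\sum_{i<j}\xi_i\bigl(T_j(u)-T_i(u)\bigr).
\]
Hence, by \eqref{CS},
\[
|\partial_wT_j(u)|\lesssim\|w\|\bigl(|T_j(u)|+\|u\|/t\bigr),\qquad j\le n .
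\]
Substituting in \eqref{norm}, and using \eqref{CS} once more, gives $|\partial_w\log\|u\||\lesssim\|w\|$. This applies in particular to $u=w$. So for small $\gamma_0$ the standing bounds persist along the whole segment from $f$ to $g$. The lemma follows by integration, since $|T_n(u)|\le\|u\|/t$.
\end{proof}

\subsection{Deep scales}
For an integer $m\ge1$, let $X=X(\NN,c,m)$ be the set of $f\in\NN$ with the following properties:
\begin{itemize}
\item the orbit of $c$ is bounded, and $|D_j|\ge1/m$ for all $j$;
\item whenever $t\ge m$ and $A_n\le t\le a_n$, we have $S_n\le t^{1/2}$, and $t|T_n(u)|\ge\|u\|/m$ for some $u\ne0$.
\end{itemize}
Constants may now depend on $m$, but not on the parameter $\theta\in(0,1)$ introduced next.

Say that $t\ge m$ is \emph{deep} for $f\in X$ if $A_n\le t\le\theta a_n$ for some $n$. This $n$ is unique, and we write $\|\cdot\|_{f,t}$ for the corresponding norm \eqref{norm}. We have $D_n^2\asymp a_n|D_{n+1}|$ and $|D_n|\lesssim A_n$. So at a deep scale
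\begin{equation}\label{deep}
s_n\le\theta|D_n|/t,\qquad t^{1/2}\lesssim|D_n|\lesssim t .
\end{equation}
If $t<t'$ are both deep, with times $n\le n'$, then
\begin{equation}\label{mono}
\|u\|_{f,t'}\ge(t'/t)^{1/2}\|u\|_{f,t}.
\end{equation}
This is clear for $n=n'$, and for $n<n'$ it follows from $a_n\ge t$. For a small constant $\gamma$ and a deep $t$, consider the ellipsoid
\[
\Omega(f,t)=\{f+w:\ \|w\|_{f,t}<\gamma\}.
\]
Since $|T_j(u)|\lesssim(1+S_n)|u|$, it contains a Euclidean ball about $f$ of radius $\asymp t^{-3/2}$.

\begin{lem}\label{cover}
There are $\gamma$, $t_*$ and $C$ such that the following holds for all sufficiently small $\theta$. If $Y\subset X$, and $t\ge t_*$ and $t'\ge\theta^{-2}t$ are deep for every $f\in Y$, then
\[
\meas\bigcup_{f\in Y}\Omega(f,t')\le C\theta\,\meas\bigcup_{f\in Y}\Omega(f,t).
\]
\end{lem}

\begin{proof}
Let $f\in Y$, and let $n$ be its time at the scale $t$. Write $\|\cdot\|=\|\cdot\|_{f,t}$ and $D_n=D_n(f)$. For a critical point $c'$, put $\Phi(h)=x_n(h)-c'(h)$. Then
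\[
\partial_u\Phi(h)=D_n(h)T_n^h(u)+O(|u|),
\]
and $|u|\lesssim t^{-1/4}|D_n|\|u\|/t$ by \eqref{deep}. So by Lemma \ref{vary},
\begin{equation}\label{upper}
|\partial_u\Phi(h)|\lesssim|D_n|\,\|u\|/t\qquad\text{when }\|h-f\|\le\gamma_0 .
\end{equation}
Let $u_*$ be the vector provided by the definition of $X$, with $\|u_*\|=1$. If $\gamma$ is small and $t_*$ is large, the same lemma gives
\begin{equation}\label{lower}
|\partial_{u_*}\Phi(h)|\gtrsim|D_n|/t\qquad\text{when }\|h-f\|\le9\gamma .
\end{equation}

Suppose that $g\in Y$, with time $n'$, and that some $h$ lies in $\Omega(f,t)\cap\Omega(g,t)$. We claim that $n=n'$. By symmetry it is enough to rule out $n<n'$. By \eqref{deep} and \eqref{upper}, $s_n(h)\lesssim(\theta+\gamma)|D_n|/t$, and so $a_n(h)\gtrsim t/(\theta+\gamma)$. But if $n<n'$, Lemma \ref{vary} applied at $g$ gives $a_n(h)\le2a_n(g)\le2t$. This is a contradiction when $\gamma$ and $\theta$ are small.

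Comparing both maps with $h$, we see that $\|\cdot\|_{g,t}$ and $\|\cdot\|$ agree up to a factor $4$, and that $D_n(g)\asymp D_n$. Hence $\Omega(g,t)$ lies in the $9\gamma$-ball about $f$. By \eqref{mono}, $\Omega(g,t')$ lies in the $\theta\gamma$-ball about $g$ for the norm $\|\cdot\|_{g,t}$. Applying \eqref{deep} and \eqref{upper} at $g$, we conclude that $\Omega(g,t')$ is contained in
\[
\Sigma(f)=\{h:\ \|h-f\|<9\gamma,\ \ s_n(h)\le C'\theta|D_n|/t\}.
\]
By \eqref{lower}, each line parallel to $u_*$ meets $\Sigma(f)$ in a set of $\|\cdot\|$-length $O(\theta)$. Fubini's theorem gives $\meas\Sigma(f)\lesssim\theta\meas\Omega(f,t)$.

Finally, choose a maximal disjoint family of ellipsoids $\Omega(f_i,t)$, $f_i\in Y$. Every $\Omega(g,t)$, $g\in Y$, meets one of them. So the sets $\Sigma(f_i)$ cover all the $\Omega(g,t')$, and summing over $i$ proves the lemma.
\end{proof}

\section{Consequences}

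\subsection{Proof of Theorem \ref{trans}}
Let $u\in E'$ and $n=n(c,\rho)$. If $n=\infty$ then $T_n(u)=W_\rho(c)$. Otherwise \eqref{coh} and \eqref{TW} give
\[
|T_n(u)-W_\rho(c)|\le\|W_\rho\|_\rho/|D_{n+1}|\le o(1)|W_\rho|_\CC ,
\]
because $n\to\infty$ as $\rho\to0$. The theorem follows from Proposition \ref{rank} and \eqref{slow}. \qed

\subsection{Proof of Theorem \ref{param}}
By Lemma \ref{good}, every pair $(f,c)$, where $f$ has large derivatives and $c\in\CC$, belongs to one of countably many sets $X(\NN,c,m)$. Fix such a set $X$. Take $\theta$ small, and put
\[
t_j=\theta^{-2j},\qquad M=\theta^{-10}.
\]
Let $Y_N$ be the set of $f\in X$ for which at least $\eta N/2+1$ of the numbers $t_j\in[t_*,t_N]$ are deep.

If $A_{i+1}>MA_i$ and $A_i\ge m$, then every $t\in[A_i,\theta A_{i+1}/2]$ is deep. This interval contains at least
\[
0.3\,\frac{\log(A_{i+1}/A_i)}{\log(1/\theta)}
\]
of the numbers $t_j$, and the intervals for different $i$ are disjoint. Suppose that \eqref{shallow} fails at $n$, and define $N$ by $t_N\le A_n<t_{N+1}$. Then at least $0.6\eta N-O(1)$ of the $t_j\le t_N$ are deep. So if $c$ is not $\eta$-shallow, then $f\in Y_N$ for infinitely many $N$.

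Split $Y_N$ into at most $2^{N+1}$ classes, according to which of the $t_j\in[t_*,t_N]$ are deep. Apply Lemma \ref{cover} to consecutive deep scales of one class. It shows that the union of the ellipsoids at the last deep scale has measure $O((C\theta)^{\eta N/2})$. This union contains the $r_N$-neighborhood of the class, where $r_N\asymp t_N^{-3/2}=\theta^{3N}$. So, if $\theta$ is small, the $r_N$-neighborhood of $Y_N$ has measure
\[
\lesssim2^N(C\theta)^{\eta N/2}\le\theta^{\eta N/4}\asymp r_N^{\eta/12}.
\]
Therefore $Y_N$ is covered by $O(r_N^{\eta/12-(d-1)})$ balls of radius $r_N$. Since $r_N$ decreases geometrically, $\limsup Y_N$ has Hausdorff dimension at most $d-1-\eta/12$. \qed

\subsection{Proof of Theorem \ref{determ}}
Let $\eta=10^{-3}$, and let $M$ be such that \eqref{shallow} holds for all $c\in\CC$.

\emph{Step 1: returns are not too close.} We show that, for every $c\in\CC$,
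\begin{equation}\label{first}
s_n\gtrsim A_{n+1}^{-2\eta},\qquad |D_n|\gtrsim A_n^{1-4\eta}.
\end{equation}
For $n\ge1$ put
\[
P_n=\sum_{j<n}a_j\sqrt{s_j},\qquad R_n=\frac{P_n}{A_n},\qquad\lambda_n=\frac{A_{n+1}}{A_n}.
\]
Suppose that $s_n$ is small. Put $\rho=s_n/(2M)^2$, and cut the orbit at its visits $\tau<n$ to $U(\rho)$. Such a visit contributes at most $a_\tau\sqrt\rho$ to $P_n$. By Lemma \ref{sums}(a), the stretch that precedes it contributes $o(1)a_\tau\sqrt\rho$. By the same lemma with $K=(2M)^2$, the last stretch contributes $o(1)a_n\sqrt\rho$. So there is $\delta>0$ such that
\[
P_n\le2\sqrt\rho\,A_{n+1},\quad\text{that is,}\quad\sqrt{s_n}\ge MR_n/\lambda_n,\qquad\text{whenever }s_n\le\delta .
\]
In this case
\[
R_{n+1}=\frac{P_n+a_n\sqrt{s_n}}{A_{n+1}}\ge\frac{R_n}{\lambda_n}\Bigl(1+M\,\frac{\lambda_n-1}{\lambda_n}\Bigr),
\]
which is at least $R_n$ if $\lambda_n\le M$. If $s_n>\delta$, then $R_{n+1}\ge\min(R_n,\sqrt\delta)$, because $R_{n+1}$ is an average of $R_n$ and $\sqrt{s_n}$. In all cases $R_{n+1}\ge R_n/\lambda_n$. Hence
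\[
R_n\gtrsim\prod_{j<n,\ \lambda_j>M}\lambda_j^{-1},\qquad
\sqrt{s_n}\gtrsim\prod_{j\le n,\ \lambda_j>M}\lambda_j^{-1}.
\]
With \eqref{shallow}, this gives the first bound in \eqref{first}. The second follows from Lemma \ref{sums}(b), with $\rho\asymp A_n^{-2\eta}$.

\emph{Step 2: binding.} Let $y\in J$ be close to, but different from, a point $c'\in\CC$, and put $s=s(y)$. Let $p=p(y)$ be the largest integer such that, for the orbit of $c'$,
\[
|fy-fc'|A_p\le c_0\qquad\text{and}\qquad A_p\le s^{-2}.
\]
By \eqref{first} and $|D_p|\lesssim A_p$, we have $A_{p+1}\lesssim A_pA_{p+1}^{2\eta}$. Since $A_{p+1}\gtrsim s^{-2}$, it follows that $|D_p|\gtrsim s^{-2+12\eta}$. By (D),
\begin{equation}\label{bind}
|Df^{p+1}(y)|\gtrsim s^{-1+12\eta},\qquad A(y,p+1)\lesssim1/s .
\end{equation}

Fix $\rho_0$ so small that the derivative in \eqref{bind} is at least $s^{-0.9}$ on $J\cap U(\rho_0)$, and that the factors $o(1)$ in Lemma \ref{sums}(a) are at most $1$ for $K=1$ and $\rho=\rho_0$. We also require that $\rho_0<2^{-15}$ and that $U(\rho_0)$ contain no point of $f(\CC)$.

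For $c\in\CC$, let $n_1$ be the first visit of the orbit $(x_j)$ to $U(\rho_0)$. Put $p_i=p(x_{n_i})$, and let $n_{i+1}$ be the first visit at or after the time $n_i+p_i+1$. The sequence $n_i$ may be finite or empty. Call the times from $n_i+p_i+1$ to $n_{i+1}$ a \emph{free stretch}, and put
\[
\ell_i=\log\frac1{s_{n_i}},\qquad G_i=\Bigl|\frac{D_{n_{i+1}}}{D_{n_i}}\Bigr|,\qquad b_i=\log\frac{A_{n_i}}{|D_{n_i}|}.
\]
By the term $j=0$ in Lemma \ref{sums}(a), the derivative along a free stretch is at least $\rho_0^{1/2}$. So
\[
G_i\ge e^{0.4\ell_i}\qquad\text{and}\qquad G_i\gtrsim e^{(1-12\eta)\ell_i}.
\]
By (M), the free stretch has length $O(\log G_i)$. By \eqref{bind} and Lemma \ref{sums}(a),
\[
e^{b_{i+1}}\le\frac{e^{b_i}+Ce^{\ell_i}}{G_i}+\frac1{\rho_0}.
\]
So there is a constant $C_1$ such that $\beta_i=\max(b_i-C_1,0)$ satisfies
\begin{equation}\label{beta}
\beta_{i+1}\le\max(\beta_i-\ell_i/3,\ 12\eta\,\ell_i).
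\end{equation}

\emph{Step 3: the total depth of the close returns.} Let $t$ be large and $A_n\le t$. The following sums run over the $i$ with $n_i<n$. By \eqref{first}, the last of these indices has $\ell_i\le2\eta\log t+O(1)$. Together with $G_i\ge e^{0.4\ell_i}$ and $|D_{n_i}|\le t$, this gives
\[
\sum\ell_i\le3\log t .
\]
Call $i$ \emph{close} if $\ell_i>\ell_*=\max(10C_1,2\log M)$.

If $i$ is close and $b_i\le\ell_i/2$, then $\lambda_{n_i}\ge e^{\ell_i-b_i}\ge e^{\ell_i/2}>M$. By \eqref{shallow}, these indices contribute at most $2\eta\log t+O(1)$ to $\sum\ell_i$.

If $i$ is close and $b_i>\ell_i/2$, then $\beta_i\ge0.4\ell_i$, and \eqref{beta} gives $\beta_{i+1}\le\beta_i-\ell_i/3$. For every other $i$ it gives $\beta_{i+1}\le\beta_i+12\eta\ell_i$. So, apart from the last index, the close indices of this second kind contribute at most $3\beta_1+36\eta\sum\ell_i$. Altogether,
\begin{equation}\label{close}
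\sum_{i\text{ close}}\ell_i\le112\,\eta\log t+O(1)\le\tfrac14\log t .
\end{equation}

\emph{Step 4: time versus scale.} Let $N(t)$ be the largest $n$ such that $A_n\le t$ for some $c\in\CC$. By the definition of binding, $p_i\le N(e^{2\ell_i})$. There are $O(\log t)$ indices $i$ with $n_i<n$, and those that are not close have bounded $p_i$. The completed free stretches have total length $O(\log t)$. By (M) and $1\lesssim|D_j|\lesssim t$ for $j\le n$, the same bound holds for the initial stretch before $n_1$ and for a final incomplete one. So for large $t$,
\[
N(t)\le C_2\log t+\sum_{i\text{ close}}N(e^{2\ell_i}),
\]
and $\sum_{i\text{ close}}2\ell_i\le\frac12\log t$ by \eqref{close}. In particular each argument $e^{2\ell_i}$ is at most $\sqrt t$. By induction, $N(t)\le C_3\log t$ for all $t\ge2$, provided $C_3\ge2C_2$ is large enough.

Thus $A_n\ge e^{n/C_3}$ for large $n$, and by \eqref{first} the derivative $|D_n|$ grows exponentially. \qed

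\subsection{Proof of Theorem \ref{main}}
By Theorem \ref{determ}, a map with large derivatives that is not Collet--Eckmann has a point of $\CC$ that is not $10^{-3}$-shallow. Theorem \ref{param} gives the result, with $\eps_0=10^{-3}/12$. \qed

\end{document}
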